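\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Ex}{\mathbb E}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\skw}{skew}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\dist}{dist}

\title{On the best constant in Korn's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the best constant in Korn's first inequality in $L^p$, for
every $1<p<\infty$ and every dimension $n\ge2$. The norm of the
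antisymmetric gradient is at most $p^*-1$ times that of the symmetric
gradient, where $p^*=\max\{p,p/(p-1)\}$. For the full gradient the
constant is $(1+(p-1)^2)^{1/2}$ when $p\ge2$. When $p<2$ it is an
explicit supremum in one variable, which exceeds $(1+(p^*-1)^2)^{1/2}$
for $p$ near $2$. The constants are unchanged if the symmetric gradient
is replaced by its trace-free part, or if the field is required to be
divergence free. We also find the best weak-type $(p,p)$ constant for
the antisymmetric gradient, for all $1\le p<\infty$. The upper bounds
hold for every contractive system of second-order Riesz transforms.
Applications include the Biot--Savart law, the div--curl inequality,
planar geometric rigidity, and the weak-type norms of the
Beurling--Ahlfors transform.
\end{abstract}

\section{Introduction}

Korn's inequality, the basic coercivity estimate of linear elasticity,
says that the strain of a displacement controls its whole gradient. For
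an $n\times n$ matrix $M$, let $\sym M$ and $\skw M$ be its symmetric and
antisymmetric parts, let $\dev M=\sym M-n^{-1}(\tr M)I$, and let $|M|$ be
its Hilbert--Schmidt norm. For a vector field $u$ on $\R^n$ put
\[
 Eu=\sym\nabla u,\qquad E_0u=\dev\nabla u,\qquad Au=\skw\nabla u.
\]
Thus $|E_0u|\le|Eu|$, with equality where $\dv u=0$. Korn's first
inequality is
\[
 \|\nabla u\|_p\le C\|Eu\|_p,\qquad
 u\in C_c^\infty(\R^n;\R^n),\quad 1<p<\infty.
\]
For $p=2$, integration by parts gives the best constant $\sqrt2$.

Throughout the paper, $p^*=\max\{p,p/(p-1)\}$ and $\kappa=p^*-1$. For
$0\le\tau\le1$ define $C_p(\tau)=(\tau^2+\kappa^2)^{1/2}$ if $p\ge2$, and
\begin{equation}\label{eq:C}
 C_p(\tau)^p=\tau^p+\kappa\sup_{y\ge\kappa}
 \frac{(\tau^2+y^2)^{p/2}-\tau^p}{\kappa+(y-\kappa)(1+y)^{p-1}}
 \qquad\text{if }1<p<2.
\end{equation}
We shall see that $C_p(0)=\kappa$ for all $p$. Put also
\[
 w_p=\frac2{\Gamma(p+1)}\quad(1\le p\le2),\qquad
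 w_p=\frac{p^{p-1}}2\quad(2\le p<\infty).
\]

\begin{theorem}\label{thm:korn}
Let $n\ge2$, let $\Omega\subset\R^n$ be a nonempty open set, and let
$u\in C_c^\infty(\Omega;\R^n)$. For $1<p<\infty$,
\begin{equation}\label{eq:korn}
 \|Au\|_p\le(p^*-1)\|E_0u\|_p,\qquad
 \|\nabla u\|_p\le C_p(1)\|E_0u\|_p.
\end{equation}
For $1\le p<\infty$ and $\lambda>0$,
\begin{equation}\label{eq:korn-weak}
 \lambda^p\,|\{|Au|>\lambda\}|\le w_p\|E_0u\|_p^p,\qquad
 \lambda\,|\{|\nabla u|>\lambda\}|\le2\|E_0u\|_1.
\end{equation}
All four constants are best possible for every $n$ and $\Omega$, even
among divergence-free fields. In particular, they are also the best
constants when $E_0u$ is replaced by $Eu$.
\end{theorem}

By density, \eqref{eq:korn} extends to $W^{1,p}_0(\Omega;\R^n)$.

The upper bounds are a case of a theorem on Fourier multipliers. Let
$H_1,H_2$ be finite-dimensional real Hilbert spaces, let
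$a_{ij}:H_1\to H_2$ be linear maps, and suppose that
\begin{equation}\label{eq:symbol}
 m(\xi)=\sum_{i,j=1}^na_{ij}\frac{\xi_i\xi_j}{|\xi|^2}
 \qquad\text{satisfies}\qquad
 \|m(\xi)\|_{H_1\to H_2}\le1\quad(\xi\ne0).
\end{equation}
Set $m(0)=0$, and let $T$ be the operator with multiplier $m$ on
$X=\R^n$ or $X=\T^n$. The torus carries its invariant probability
measure. Since $m$ is real and even, $T$ is a contraction from
$L^2(X;H_1)$ to $L^2(X;H_2)$. Its adjoint $T^*$ is of the same form.

\begin{theorem}\label{thm:general}
Assume \eqref{eq:symbol}, and let $f\in L^p(X;H_1)\cap L^2(X;H_1)$. Then,
for $0\le\tau\le1$ and $\lambda>0$,
\begin{align}
 \big\|(\tau^2|f|^2+|Tf|^2)^{1/2}\big\|_p&\le C_p(\tau)\|f\|_p
   &&(1<p<\infty),\label{eq:strong}\\
 \lambda^p\,|\{|Tf|>\lambda\}|&\le w_p\|f\|_p^p
   &&(1<p<\infty),\label{eq:weak}\\
 \lambda\,|\{|f|+|Tf|>\lambda\}|&\le2\|f\|_1
   &&(p=1).\label{eq:weak1}
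\end{align}
\end{theorem}

All three estimates come from one integral inequality,
Theorem~\ref{thm:integral}, which we state once Burkholder's function has
been introduced.

\subsection{Historical background}

Korn's inequalities in $L^2$ were put on a firm basis by Friedrichs
\cite{Fr}. Horgan \cite{Ho} surveys their best constants and the role of
these constants in mechanics; see also Lewicka and M\"uller \cite{LM}.
The $L^p$ inequality follows from the Calder\'on--Zygmund theory. It
fails for $p=1$ by Ornstein's theorem \cite{Or}, and Conti, Faraco, and
Maggi \cite{CFM} gave a proof of this failure by laminates.

The constants of Theorem~\ref{thm:korn} first appeared in probability.
Burkholder \cite{Bu} proved that $p^*-1$ is the best $L^p$ constant for
martingale transforms, and that $w_p$ is the best weak-type constant for
$p\le2$. The case $p>2$ is due to Suh \cite{Su}. The martingale analogue
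of \eqref{eq:strong} was studied by Boros, Janakiraman, and Volberg
\cite{BJV}. Ivanisvili \cite{Iv} solved it for all $\tau$, and found that
for $p<2$ the best constant can exceed $(\tau^2+\kappa^2)^{1/2}$.

The closest earlier work on our problem is that of Cassese \cite{Ca}. He
treated the first inequality in \eqref{eq:korn}, with $Eu$ on the right,
as an analogue of Iwaniec's conjecture on the Beurling--Ahlfors
transform. He related the expected value $p^*-1$ to Morrey's problem, and
proved that the best constant lies between $p^*-1$ and $\sqrt3\,(p^*-1)$
in every dimension. Theorem~\ref{thm:korn} removes the factor $\sqrt3$.

Iwaniec's conjecture was recently proved by Agazzi and collaborators
\cite{Ag}, after Guerra \cite{Gu} had treated symmetric matrices. They
showed that Burkholder's weak-type function gives a quasiconvex integrand
on $2\times2$ matrices, and they note that the proof extends to the
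Beurling--Ahlfors transform on forms. For $n=2$, the upper bound $p^*-1$
in \eqref{eq:korn} is contained in their theorem. Our contribution to
that inequality is the case $n\ge3$.

The analytic tool is the decomposition of Br\'ezis and Strauss \cite{BS}.
Ouyang, Spector, and Stockdale \cite{OSS} used such a decomposition to
obtain a dimension-free weak-type bound for the Riesz vector. Ba\~nuelos,
Hormozi, and Volberg \cite{BHV} developed the method systematically and
point out its role in the solution of Iwaniec's problem. Their
Theorem~3.7 contains \eqref{eq:weak1} with $|Tf|$ in place of $|f|+|Tf|$.
Subsections~\ref{sec:max} and~\ref{sec:integral-proof} follow this
method. They use only two properties of $T$: it is an $L^2$ contraction,
and $T\Delta$ is a differential operator. The link with Korn's inequality
is Lemma~\ref{lem:symbol}, which recovers the rotation and the divergence
together from the trace-free strain by an operator with both properties.

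Section~\ref{sec:prelim} builds the Bellman functions and states the
integral inequality. Section~\ref{sec:proofs} proves that inequality on
the torus, deduces Theorem~\ref{thm:general} and the upper bounds of
Theorem~\ref{thm:korn}, and ends with the lower bounds in
Proposition~\ref{prop:sharp}. Section~\ref{sec:apps} contains the
applications.

\section{Preliminaries}\label{sec:prelim}

\subsection{Burkholder's weak-type function}

For $t>0$ and $x,y\ge0$, let
\[
 U_t(x,y)=\begin{cases}y^2-x^2,&x+y\le t,\\ t^2-2tx,&x+y>t.\end{cases}
\]
Equivalently, $U_t(x,y)=t^2-2tx-\big((t-x)_+^2-y^2\big)_+$. The two
formulas show that
\begin{align}
 &U_t(x,y)=\min\{y^2-x^2,\;t^2-2tx\}\quad(x\le t),\qquad
  U_t(x,y)=t^2-2tx\quad(x\ge t),\label{eq:min}\\
 &U_t(x,y)\ge t^2\mathbf 1_{\{x+y>t\}}-2tx,\label{eq:obstacle}\\
 &U_t\text{ is nondecreasing in }y,\qquad
  U_t(x,y)-U_t(x,0)\le y^2.\label{eq:mono}
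\end{align}
Moreover, $|U_t(x,y)|\le2(x+y)\min\{t,x+y\}$. This bound justifies each
use of Fubini's theorem below.

\subsection{The explicit Bellman functions}

We obtain the other Bellman functions by integrating $U_t$ in $t$. This
device goes back to Baernstein and Montgomery-Smith \cite{BM}; see
\cite{Os} for its use in martingale inequalities. For $1<p<2$, splitting
the integral at $t=x+y$ gives their formula
\begin{equation}\label{eq:mellin}
 \frac{p(2-p)}2\int_0^\infty U_t(x,y)\,t^{p-3}\,dt
 =(y-\kappa x)(x+y)^{p-1},\qquad\kappa=\frac1{p-1}.
\end{equation}

\begin{lemma}\label{lem:strong}
Let $1<p<2$ and $0\le\tau\le1$. There is $\alpha>0$ such that
\begin{equation}\label{eq:major}
 (\tau^2x^2+y^2)^{p/2}-C_p(\tau)^px^p\le\alpha(y-\kappa x)(x+y)^{p-1}
 \qquad(x,y\ge0).
\end{equation}
Moreover, $C_p(\tau)\ge(\tau^2+\kappa^2)^{1/2}$, with equality if and
only if
\begin{equation}\label{eq:criterion}
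 \kappa(1+\kappa)^{2-p}+\tau^p(\tau^2+\kappa^2)^{1-p/2}\le\tau^2+\kappa^2.
\end{equation}
Equality holds whenever $\tau^2\le1/3$.
\end{lemma}

\begin{proof}
Put $g(y)=(\tau^2+y^2)^{p/2}-\tau^p$ and
$b(y)=\kappa+(y-\kappa)(1+y)^{p-1}$. Then $g(0)=b(0)=0$,
$b(\kappa)=\kappa$, and
\[
 b'(y)=py(1+y)^{p-2},\qquad
 r(y):=\frac{g'(y)}{b'(y)}=\Big(\frac{(1+y)^2}{\tau^2+y^2}\Big)^{1-p/2}.
\]
The function $r$ increases on $(0,\tau^2)$ and decreases to $1$ on
$(\tau^2,\infty)$. Hence $\gamma=g\circ b^{-1}$ is convex on $[0,z_0]$
and concave on $[z_0,\infty)$, where $z_0=b(\tau^2)<\kappa$. Let
$\sigma=\sup_{z\ge\kappa}\gamma(z)/z$, so that
$C_p(\tau)^p=\tau^p+\kappa\sigma$. By homogeneity and continuity we may
take $x=1$ in \eqref{eq:major}, which then reads
\[
 \gamma(z)\le\kappa\sigma+\alpha(z-\kappa)\qquad(z\ge0).
\]

Suppose first that $\kappa\gamma'(\kappa)\le\gamma(\kappa)$. This is
condition \eqref{eq:criterion}. The tangent to $\gamma$ at $\kappa$ lies
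above $\gamma$ on $[z_0,\infty)$ and is nonnegative at $0$. By convexity
it also lies above $\gamma$ on $[0,z_0]$. Thus
$\sigma=\gamma(\kappa)/\kappa$, that is,
$C_p(\tau)^2=\tau^2+\kappa^2$, and we take $\alpha=\gamma'(\kappa)$.

Suppose next that $\kappa\gamma'(\kappa)>\gamma(\kappa)$. The function
$z\gamma'(z)-\gamma(z)$ starts from $0$, increases up to $z_0$, and then
decreases. It is positive at $\kappa$, hence on $(0,\kappa]$. So
$\gamma(z)/z$ increases up to a point beyond $\kappa$. It follows that
$\sigma>\gamma(\kappa)/\kappa$ and that $\gamma(z)\le\sigma z$ for all
$z\ge0$. We take $\alpha=\sigma$.

Finally, if $\tau^2\le\kappa/(\kappa+2)$, then $r(0+)\ge r(\kappa)$. Thus
$\gamma'\ge\gamma'(\kappa)$ on $(0,\kappa)$, and the first case occurs.
Since $\kappa>1$, this covers $\tau^2\le1/3$.
\end{proof}

For $\tau=1$ and $p\uparrow2$, the left side of \eqref{eq:criterion}
minus the right side is
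\[
 \big(\tfrac32\log2-1\big)(2-p)+O\big((2-p)^2\big).
\]
As $\frac32\log2>1$, we have $C_p(1)>(1+\kappa^2)^{1/2}$ for $p<2$ close
to $2$.

\begin{lemma}\label{lem:weak}
For $1<p<2$ there is a probability measure $\nu$ on $(0,\infty)$ such
that
\[
 W(x,y):=\int U_{1+r}(x,y)\,d\nu(r)\ge\mathbf 1_{\{y\ge1\}}-w_px^p
 \qquad(x,y\ge0).
\]
\end{lemma}

\begin{proof}
The function
$\phi(r)=\Gamma(p-1)^{-1}\int_0^\infty e^{-s}(r+s)^{p-2}\,ds$ decreases
from $1$ to $0$ and satisfies $\phi-\phi'=r^{p-2}/\Gamma(p-1)$. Let
$d\nu=-\phi'(r)\,dr$. By the definition of $U_t$,
\[
 W(x,1)=1-x^2+\int_0^x\big((x-r)^2-2(x-r)\big)\,d\nu(r).
\]
At $x=0$ this function has value $1$ and derivative $0$. Its second
derivative is $-2(\phi-\phi')(x)$. Therefore $W(x,1)=1-w_px^p$. By
\eqref{eq:mono}, $W(x,y)\ge W(x,1)$ for $y\ge1$, and
$W(x,y)\ge W(x,0)\ge W(x,1)-1$ for all $y$.
\end{proof}

For $p>2$ we argue by duality, and only the values $x=0$ and $x=1$ are
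needed.

\begin{lemma}\label{lem:dual}
Let $p>2$ and $q=p/(p-1)$. For $x\in\{0,1\}$ and $y\ge0$,
\[
 Q(x,y):=\frac{q(2-q)}2\int_0^{1/2}U_t(x,y)\,t^{q-3}\,dt
 +q2^{1-q}(y^2-x^2)\ge y^q-p2^{1-q}x.
\]
\end{lemma}

\begin{proof}
We have $U_t(0,y)\le y^2$ and
$\frac{q(2-q)}2\int_{1/2}^\infty t^{q-3}\,dt=q2^{1-q}$. So
\eqref{eq:mellin}, with exponent $q$, gives $Q(0,y)\ge y^q$. For
$t\le1/2$ we have $U_t(1,y)=t^2-2t\ge U_t(0,y)-2t$. Hence
\[
 Q(1,y)\ge Q(0,y)-\frac{q(2-q)}{q-1}\,2^{1-q}-q2^{1-q}
 =Q(0,y)-p2^{1-q}.\qedhere
\]
\end{proof}

\subsection{The integral estimate}

A bar denotes the mean over $\T^n$.

\begin{theorem}\label{thm:integral}
Assume \eqref{eq:symbol}. For $f\in L^2(\T^n;H_1)$, $Y\in H_2$, and
$t>0$,
\begin{equation}\label{eq:jensen}
 \int_{\T^n}U_t\big(|f|,|Y+Tf|\big)\le U_t\big(|\bar f|,|Y|\big).
\end{equation}
In particular,
\begin{equation}\label{eq:integral}
 \int_{\T^n}U_t\big(|f|,|Tf|\big)\le0.
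\end{equation}
\end{theorem}

The second statement follows from the first because $U_t(x,0)\le0$. For
the planar Beurling--Ahlfors transform, \eqref{eq:jensen} is the
quasiconvexity theorem of \cite{Ag}.

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{The variational problem}\label{sec:max}

The next lemma is a vector-valued form of the Br\'ezis--Strauss
decomposition. We include its short proof.

\begin{lemma}\label{lem:decomp}
Let $f\in L^2(\T^n;H_1)$ and $t>|\bar f|$. There are a measurable set
$N\subset\T^n$ and a function $h:\T^n\to H_1$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|h|\le t$ almost everywhere, and $\bar h=\bar f$;
\item $h=f$ and $Th=Tf$ almost everywhere outside $N$;
\item $t|N|\le\int_N|f|$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $W^{1,2}(\T^n;H_1)$ consider the continuous concave functional
\[
 J(v)=\int_{\T^n}\Big(\langle f,v\rangle-\frac12|\nabla v|^2-t|v|\Big).
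\]
By Poincar\'e's inequality,
\[
 J(v)\le c\|f\|_2\|\nabla v\|_2-\tfrac12\|\nabla v\|_2^2
        -(t-|\bar f|)\,|\bar v|.
\]
Thus maximizing sequences are bounded, and $J$ has a maximizer $v$. Put
$N=\{v\ne0\}$ and $h=f+\Delta v$.

For smooth $\varphi$, compare $v$ with $v\pm\varepsilon\varphi$ and let
$\varepsilon\downarrow0$. This gives
\[
 \Big|\int\langle f,\varphi\rangle
     -\int\langle\nabla v,\nabla\varphi\rangle\Big|\le t\|\varphi\|_1.
\]
So the distribution $h$ is a function with $|h|\le t$, and (i) holds.

It follows that $\Delta v\in L^2$, and so $v\in W^{2,2}$. The gradient of
a Sobolev function vanishes almost everywhere on the zero set of the
function. Applying this to $v$ and then to $\nabla v$, we find that
$\nabla^2v=0$ almost everywhere outside $N$. By \eqref{eq:symbol},
\[
 h-f=\Delta v,\qquad Th-Tf=\sum_{i,j}a_{ij}\,\partial_i\partial_jv.
\]
This proves (ii).

Differentiating $J(sv)$ at $s=1$ gives $\int\langle h,v\rangle=t\int|v|$.
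With $|h|\le t$, this forces $h=tv/|v|$ almost everywhere on $N$. Let
$\rho=(|v|^2+\varepsilon^2)^{1/2}$. Then $v/\rho\in W^{1,2}$, and
\[
 \int\Big\langle f-h,\frac v\rho\Big\rangle
 =\int\sum_i\Big(\frac{|\partial_iv|^2}\rho
     -\frac{\langle v,\partial_iv\rangle^2}{\rho^3}\Big)\ge0.
\]
As $\varepsilon\downarrow0$, dominated convergence gives
$\int_N\big(\langle f,v/|v|\rangle-t\big)\ge0$, which implies (iii).
\end{proof}

\subsection{Proof of the integral estimate}\label{sec:integral-proof}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
By \eqref{eq:min}, $U_t(x,y)\le t^2-2tx$ everywhere. So the left side of
\eqref{eq:jensen} is at most $t^2-2t|\bar f|$. Again by \eqref{eq:min},
it remains to bound it by $|Y|^2-|\bar f|^2$ when $|\bar f|<t$.

Take $N$ and $h$ from Lemma~\ref{lem:decomp}. Since $m(0)=0$ and
$\|m\|\le1$, Parseval's identity gives
\[
 \int_{\T^n}\big(|Y+Th|^2-|h|^2\big)\le|Y|^2-|\bar f|^2.
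\]
On $N$ the integrand is at least $-t^2$. Outside $N$ we have
$|f|=|h|\le t$ and $Tf=Th$. Hence
\[
 \int_{\T^n\setminus N}U_t\big(|f|,|Y+Tf|\big)
 \le\int_{\T^n\setminus N}\big(|Y+Th|^2-|h|^2\big)
 \le|Y|^2-|\bar f|^2+t^2|N|.
\]
On the other hand, (iii) gives
\[
 \int_NU_t\big(|f|,|Y+Tf|\big)\le t^2|N|-2t\int_N|f|\le-t^2|N|.
\]
Adding the last two estimates completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $X=\T^n$. Estimate \eqref{eq:weak1} follows from \eqref{eq:integral}
and \eqref{eq:obstacle}. For $1<p<2$, integrate \eqref{eq:integral} in
$t$. Formula \eqref{eq:mellin} and Lemma~\ref{lem:strong} give
\eqref{eq:strong}, and Lemma~\ref{lem:weak}, applied to $f/\lambda$,
gives \eqref{eq:weak}. For $p=2$ both estimates follow from
$\|Tf\|_2\le\|f\|_2$.

Let $p>2$ and $q=p/(p-1)$. We have shown that $T^*$ has norm at most
$C_q(0)=p-1$ on $L^q$. Hence $\|Tf\|_p\le(p-1)\|f\|_p$, and the triangle
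inequality in $L^{p/2}$ gives \eqref{eq:strong}. Next let
$B=\{|Tf|>\lambda\}$ and $g=\mathbf 1_B\,Tf/|Tf|$. Estimate
\eqref{eq:integral} for $T^*$, together with $\|T^*g\|_2\le\|g\|_2$,
shows that $\int Q(|g|,|T^*g|)\le0$. By Lemma~\ref{lem:dual},
$\|T^*g\|_q^q\le p2^{1-q}|B|$. Therefore
\[
 \lambda|B|\le\int\langle f,T^*g\rangle
 \le\|f\|_p\big(p2^{1-q}|B|\big)^{1/q}.
\]
Since $(p2^{1-q})^{p-1}=w_p$, this is \eqref{eq:weak}.

Now let $X=\R^n$ and $f\in C_c^\infty$. The symbol is homogeneous of
degree zero, so the estimates hold for $\ell$-periodic functions, with
Lebesgue measure on $(-\ell/2,\ell/2)^n$. The transform of the
$\ell$-periodization of $f$ is
\[
 \ell^{-n}\sum_{k\in\mathbb Z^n}m(2\pi k/\ell)\,\widehat f(2\pi k/\ell)\,
 e^{2\pi ik\cdot x/\ell},
 \qquad\widehat f(\xi)=\int_{\R^n}e^{-ix\cdot\xi}f(x)\,dx.
\]
This is a Riemann sum of a bounded, rapidly decreasing function that is
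continuous away from $0$. It converges to $Tf(x)$ for every $x$ as
$\ell\to\infty$, and Fatou's lemma gives the three estimates. For general
$f$, approximate in $L^p\cap L^2$, pass to a subsequence along which the
functions and their transforms converge almost everywhere, and use
Fatou's lemma again.
\end{proof}

\subsection{The Korn operator and sharpness}

Let $H_1$ be the space of trace-free symmetric $n\times n$ matrices, and
let $H_2$ be the orthogonal sum of the antisymmetric matrices and $\R$.
For $|\xi|=1$ and $S\in H_1$, define
\begin{equation}\label{eq:kornsymbol}
 m(\xi)S=\Big(S\xi\otimes\xi-\xi\otimes S\xi,\ \
 \sqrt{\tfrac n{n-1}}\,\langle S\xi,\xi\rangle\Big).
\end{equation}

\begin{lemma}\label{lem:symbol}
The symbol \eqref{eq:kornsymbol} satisfies \eqref{eq:symbol}. For
$u\in C_c^\infty(\R^n;\R^n)$,
\[
 T(E_0u)=\Big(Au,\ \sqrt{1-\tfrac1n}\,\dv u\Big).
\]
\end{lemma}

\begin{proof}
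The right side of \eqref{eq:kornsymbol} is a homogeneous quadratic in
$\xi$. In an orthonormal basis whose first vector is $\xi$,
\[
 |m(\xi)S|^2=2\sum_{j>1}S_{1j}^2+S_{11}^2+\frac{S_{11}^2}{n-1}.
\]
Since $\tr S=0$, we have $S_{11}^2\le(n-1)\sum_{j>1}S_{jj}^2$. Thus
$|m(\xi)S|\le|S|$.

If $S=\dev(a\otimes\xi)$, then
$S\xi=\frac12a+(\frac12-\frac1n)\langle a,\xi\rangle\xi$. Consequently
\[
 m(\xi)S=\Big(\skw(a\otimes\xi),\ \sqrt{1-\tfrac1n}\,\tr(a\otimes\xi)\Big).
\]
The Fourier transform of $\nabla u$ is $i\,\widehat u(\xi)\otimes\xi$, so
the identity follows by linearity.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:korn}]
Put $f=E_0u$. Since $1/n\le1-1/n$, Lemma~\ref{lem:symbol} gives
\[
 |Au|\le|Tf|,\qquad
 |\nabla u|^2=|f|^2+|Au|^2+\tfrac1n(\dv u)^2\le|f|^2+|Tf|^2.
\]
Now \eqref{eq:korn} follows from \eqref{eq:strong} with $\tau=0$ and
$\tau=1$, and \eqref{eq:korn-weak} from \eqref{eq:weak} and
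\eqref{eq:weak1}.
\end{proof}

For the lower bounds we use martingales and laminates, as in
\cite{CFM,BSV,Ca}. Let $\mathcal Z$ be the class of terminal values
$(F,G)$ of $\R^2$-valued martingales on finite probability spaces that
start at $(0,0)$ and satisfy $G_k-G_{k-1}=\epsilon_k(F_k-F_{k-1})$ for
some signs $\epsilon_k$. This class is invariant under the exchange of
$F$ and $G$.

\begin{lemma}\label{lem:realize}
For $(F,G)\in\mathcal Z$ and $n\ge2$ there are divergence-free fields
$u_j\in C_c^\infty((0,1)^n;\R^n)$, with uniformly bounded gradients, such
that $\sqrt2\,(|Eu_j|,|Au_j|)$ converges in distribution to $(|F|,|G|)$.
\end{lemma}

\begin{proof}
At each step, the martingale
$M_k=\frac12\operatorname{diag}(G_k+F_k,G_k-F_k)$ moves along
$e_1\otimes e_1$ or along $e_2\otimes e_2$. By the standard realization
of finite laminates by Hessians (see \cite{BSV} or
\cite[Lemma~4.1]{BHV}), there are real $\psi_j\in C_c^\infty((0,1)^2)$
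whose Hessians are uniformly bounded and converge in distribution to the
terminal value of $M_k$. The fields
$v_j=(-\partial_2\psi_j,\partial_1\psi_j)$ are divergence free, and
\[
 2|Av_j|^2=(\Delta\psi_j)^2,\qquad
 2|Ev_j|^2=(\partial_1^2\psi_j-\partial_2^2\psi_j)^2
           +4(\partial_1\partial_2\psi_j)^2.
\]
This proves the case $n=2$.

For $n>2$, extend $v_j$ periodically. Choose
$\eta_j\in C_c^\infty((0,1)^{n-2})$ with $0\le\eta_j\le1$ and with
$\eta_j=1$ on a set of measure at least $1-1/j$. Put
\[
 u_j(x',x'')=k_j^{-1}\eta_j(x'')\,\big(v_j(k_jx'),0\big),
\]
where the integer $k_j$ is so large that
$\|\nabla\eta_j\|_\infty\|v_j\|_\infty\le k_j/j$.
\end{proof}

\begin{lemma}\label{lem:stairs}
Let $p>1$, and let $V$ be continuous and homogeneous of degree $p$ on
$[0,\infty)^2$. If $\Ex V(|F|,|G|)\le0$ for all $(F,G)\in\mathcal Z$, then
\[
 V(1-s,s)+(ps-1)V(1,0)\le0\qquad(1/p\le s<1).
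\]
\end{lemma}

\begin{proof}
By continuity we may assume $s>1/p$. Let $0<\delta<s$. A martingale at
$(x,0)$, with $x>0$, can move in the direction $(1,1)$ to one of
$x(1+\delta,\delta)$ and $x(1-s,-s)$. From the first of these it can move
in the direction $(1,-1)$ to one of $x(1+2\delta,0)$ and
$x(1-s+2\delta,s)$. This cycle ends at $x(1+2\delta,0)$ with probability
$(s-\delta)/(s+\delta)$. Each of the other two outcomes has probability
$\delta/(s+\delta)$, and there we stop. Put
\[
 \varrho=(1+2\delta)^p\,\frac{s-\delta}{s+\delta},\qquad
 L=\frac\delta{s+\delta}\big(V(1-s,s)+V(1-s+2\delta,s)\big).
\]
Then $\varrho=1+2\delta(p-1/s)+O(\delta^2)$, which exceeds $1$ for small
$\delta$.

Starting from the origin, take the symmetric steps $\pm(\frac12,\frac12)$
and $\pm(\frac12,-\frac12)$. We reach $(1,0)$ with probability $1/4$, and
we stop at the other outcomes. After $k$ cycles,
\[
 0\ge\Ex V(|F|,|G|)
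 =c+\frac14\Big(\varrho^kV(1,0)+\frac{\varrho^k-1}{\varrho-1}L\Big),
\]
with $c$ independent of $k$. Letting $k\to\infty$ gives
$(\varrho-1)V(1,0)+L\le0$. Multiply by $s/(2\delta)$ and let
$\delta\downarrow0$.
\end{proof}

\begin{proposition}\label{prop:sharp}
None of the constants in \eqref{eq:korn} and \eqref{eq:korn-weak} can be
lowered, even for divergence-free fields supported in a given cube.
\end{proposition}

\begin{proof}
By scaling, we may take the cube to be $(0,1)^n$. Let $\tau\in\{0,1\}$,
and suppose that
\[
 \big\|(\tau^2|Eu|^2+|Au|^2)^{1/2}\big\|_p\le C\|Eu\|_p
\]
for all such fields. By Lemma~\ref{lem:realize}, the function
$V(x,y)=(\tau^2x^2+y^2)^{p/2}-C^px^p$ satisfies the hypothesis of
Lemma~\ref{lem:stairs}.

If $p<2$, take $s=y/(1+y)$ with $y\ge\kappa$, and multiply the conclusion
by $\kappa(1+y)^p$. We get
\[
 \kappa\big((\tau^2+y^2)^{p/2}-C^p\big)
 +(y-\kappa)(1+y)^{p-1}(\tau^p-C^p)\le0.
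\]
By \eqref{eq:C}, $C\ge C_p(\tau)$. If $p\ge2$, apply the lemma to
$V(y,x)$ with $s=1/p$. Then $V(1,p-1)\le0$, and again $C\ge C_p(\tau)$.

The sharpness theorems of Burkholder \cite{Bu} for $1\le p\le2$ and of
Suh \cite{Su} for $p>2$ say that $w_p$ is the least constant $w$ such that
\[
 \lambda^p\,\mathbb P(|G|>\lambda)\le w\,\Ex|F|^p
 \qquad\text{for all }(F,G)\in\mathcal Z\text{ and }\lambda>0.
\]
(Stopping replaces the maximal function by a terminal value, and a random
initial sign makes the martingales start at the origin.) By
Lemma~\ref{lem:realize}, $\|\sqrt2\,Eu_j\|_p^p\to\Ex|F|^p$ and
\[
 \liminf_{j\to\infty}|\{\sqrt2\,|Au_j|>\lambda\}|\ge\mathbb P(|G|>\lambda).
\]
So $w_p$ is optimal in the first inequality of \eqref{eq:korn-weak}.
Since $|\nabla u|\ge|Au|$ and $w_1=2$, the second is sharp as well.
\end{proof}

This completes the proof of Theorem~\ref{thm:korn}.

\section{Applications}\label{sec:apps}

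Several other classical estimates are governed by symbols of the form
\eqref{eq:symbol}. We write
$|\operatorname{curl}u|^2=\sum_{i<j}(\partial_iu_j-\partial_ju_i)^2=2|Au|^2$.

\begin{corollary}
Let $n\ge2$. The following inequalities hold, and each constant is best
possible. In \textup{(a)--(c)}, $u\in C_c^\infty(\R^n;\R^n)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item \textup{(Biot--Savart law.)} If $\dv u=0$ and $1<p<\infty$, then
\[
 \|Eu\|_p\le\frac{p^*-1}{\sqrt2}\|\operatorname{curl}u\|_p,\qquad
 \|\nabla u\|_p\le\frac{C_p(1)}{\sqrt2}\|\operatorname{curl}u\|_p.
\]
\item \textup{(Div--curl inequality.)} If $1<p<2$, then
\[
 \|\nabla u\|_p\le\sqrt{1-\tfrac1n}\;C_p\Big(\tfrac1{\sqrt{n-1}}\Big)\,
 \big\|\big((\dv u)^2+|\operatorname{curl}u|^2\big)^{1/2}\big\|_p.
\]
For $n\ge4$ the constant equals
$\big(\frac1n+\frac{n-1}{n(p-1)^2}\big)^{1/2}$.
\item \textup{(Geometric rigidity.)} If $n=2$ and $1<p<\infty$, then
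\[
 \|\nabla u\|_p\le C_p(1)\,\|\dist(I+\nabla u,SO(2))\|_p.
\]
\item \textup{(Beurling--Ahlfors transform.)} Let $\mathcal S$ have
multiplier $\bar\xi/\xi$ on $\C$. For $1\le p<\infty$ and complex-valued
$f\in L^p\cap L^2$,
\[
 \lambda^p\,|\{|\mathcal Sf|>\lambda\}|\le w_p\|f\|_p^p.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Below, $|\xi|=1$ and $B$ is an antisymmetric matrix. Then
$\langle B\xi,\xi\rangle=0$ and $2|B\xi|^2\le|B|^2$.

(a) The symbol $m(\xi)B=2\sym(B\xi\otimes\xi)$ satisfies
$|m(\xi)B|^2=2|B\xi|^2\le|B|^2$. It maps $\skw(a\otimes\xi)$ to
$\sym(a\otimes\xi)$ when $a\perp\xi$. Thus $Eu=T(Au)$, and
\eqref{eq:strong} applies. For sharpness, exchange $F$ and $G$ in the
proof of Proposition~\ref{prop:sharp}.

(b) Let $\Lambda M=\sqrt{n/(n-1)}\,\big(\dev M+\sqrt{1-2/n}\,\skw M\big)$.
Then
\begin{equation}\label{eq:Lambda}
 |M|^2=\big(1-\tfrac1n\big)|\Lambda M|^2
       +\tfrac1n\big((\tr M)^2+2|\skw M|^2\big).
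\end{equation}
In particular, $|\Lambda(a\otimes\xi)|=|a|$. Hence the symbol
\[
 m(\xi)(d,B)=\Lambda\big((d\xi+\sqrt2B\xi)\otimes\xi\big),\qquad d\in\R,
\]
satisfies \eqref{eq:symbol}. Since
$a=\langle a,\xi\rangle\xi+2\skw(a\otimes\xi)\,\xi$, the corresponding
operator maps $f=(\dv u,\sqrt2Au)$ to $\Lambda\nabla u$. The inequality
follows from \eqref{eq:Lambda} and \eqref{eq:strong} with
$\tau^2=1/(n-1)$. The value for $n\ge4$ comes from
Lemma~\ref{lem:strong}.

For sharpness take the curl-free field $u(x)=x\min\{1,|x|^{-\beta}\}$,
where $n/p<\beta<n$. Since $\beta p>n$, its gradient is an $L^p$ limit of
gradients of test fields. The number $y=\beta/(n-\beta)$ ranges over
$(\kappa,\infty)$. In the unit ball $|f|=n$ and $\Lambda\nabla u=0$.
Outside it $|f|=(n-\beta)|x|^{-\beta}$ and $|\Lambda\nabla u|=y|f|$.
Moreover,
\[
 \frac{\int_{|x|<1}|f|^p}{\int_{|x|>1}|f|^p}
 =\frac{n^{p-1}(\beta p-n)}{(n-\beta)^p}
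 =\frac{(y-\kappa)(1+y)^{p-1}}\kappa.
\]
So $\int(\tau^2|f|^2+|\Lambda\nabla u|^2)^{p/2}\big/\int|f|^p$ equals the
right side of \eqref{eq:C}, with this $y$ in place of the supremum.

(c) In the plane, $\dev R=0$ for every rotation $R$. Hence
$|E_0u|\le\dist(I+\nabla u,SO(2))$, and \eqref{eq:korn} applies. As
$\varepsilon\downarrow0$,
$\varepsilon^{-1}\dist(I+\varepsilon\nabla u,SO(2))$ converges uniformly
to $|Eu|$. So the constant is sharp by Theorem~\ref{thm:korn}.

(d) Multiplication by $\bar\xi^2/|\xi|^2$ on $\C=\R^2$ satisfies
\eqref{eq:symbol}, so Theorem~\ref{thm:general} applies. If
$u=u_1+iu_2$ is a divergence-free test field, then
$\mathcal S\bar\partial u=\partial u$, $|\bar\partial u|=|Eu|/\sqrt2$, and
$|\partial u|=|Au|/\sqrt2$. Sharpness follows from
Proposition~\ref{prop:sharp}.
\end{proof}

Part (c) extends the constant $\sqrt2$ of Lewicka and M\"uller \cite{LM}
to all exponents. The case $p=1$ of (d) is in \cite{Gu} for real functions
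and in \cite{BHV} for complex ones.

These results concern compactly supported fields. They do not determine
the constant in Korn's second inequality, which depends on the domain.
Nor do we claim the best constant in (b) for $p>2$ and $n\ge3$.

\begin{thebibliography}{99}
\small

\bibitem{Ag}
A.~Agazzi, K.~Astala, R.~Ba\~nuelos, G.~Bruno, G.~Cassese, D.~Faraco,
A.~Guerra, M.~Hormozi, B.~Kirchheim, A.~Koski, V.~Kova\v c,
J.~Kristensen, F.~Pasqualotto, I.~Prause, E.~Saksman, V.~\v Sver\'ak,
L.~Sz\'ekelyhidi, R.~Tione, A.~Volberg, and H.~Yang,
Sharp higher integrability theory, Part I: The $L^p$-norm of the
Beurling--Ahlfors transform, preprint, 2026, arXiv:2609.28311.

\bibitem{BM}
A.~Baernstein II and S.~J.~Montgomery-Smith,
Some conjectures about integral means of $\partial f$ and
$\bar\partial f$, in \emph{Complex Analysis and Differential Equations
(Uppsala, 1997)}, Uppsala Univ., 1999, pp.~92--109.

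\bibitem{BHV}
R.~Ba\~nuelos, M.~Hormozi, and A.~Volberg,
The Br\'ezis--Strauss decomposition and its applications,
preprint, 2026, arXiv:2612.06870.

\bibitem{BJV}
N.~Boros, P.~Janakiraman, and A.~Volberg,
Perturbation of Burkholder's martingale transform and Monge--Amp\`ere
equation, \emph{Adv. Math.} \textbf{230} (2012), 2198--2234.

\bibitem{BSV}
N.~Boros, L.~Sz\'ekelyhidi Jr., and A.~Volberg,
Laminates meet Burkholder functions,
\emph{J. Math. Pures Appl.} \textbf{100} (2013), 687--700.

\bibitem{BS}
H.~Br\'ezis and W.~A.~Strauss,
Semi-linear second-order elliptic equations in $L^1$,
\emph{J. Math. Soc. Japan} \textbf{25} (1973), 565--590.

\bibitem{Bu}
D.~L.~Burkholder,
Boundary value problems and sharp inequalities for martingale transforms,
\emph{Ann. Probab.} \textbf{12} (1984), 647--702.

\bibitem{Ca}
G.~Cassese,
Korn's inequality from the viewpoint of calculus of variations,
preprint, 2026, arXiv:2603.22431.

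\bibitem{CFM}
S.~Conti, D.~Faraco, and F.~Maggi,
A new approach to counterexamples to $L^1$ estimates: Korn's inequality,
geometric rigidity, and regularity for gradients of separately convex
functions, \emph{Arch. Ration. Mech. Anal.} \textbf{175} (2005), 287--300.

\bibitem{Fr}
K.~O.~Friedrichs,
On the boundary-value problems of the theory of elasticity and Korn's
inequality, \emph{Ann. of Math.} \textbf{48} (1947), 441--471.

\bibitem{Gu}
A.~Guerra,
Quasiconvexity of the Burkholder function on symmetric matrices,
preprint, 2026, arXiv:2608.23388.

\bibitem{Ho}
C.~O.~Horgan,
Korn's inequalities and their applications in continuum mechanics,
\emph{SIAM Rev.} \textbf{37} (1995), 491--511.

\bibitem{Iv}
P.~Ivanisvili,
Inequality for Burkholder's martingale transform,
\emph{Anal. PDE} \textbf{8} (2015), 765--806.

\bibitem{LM}
M.~Lewicka and S.~M\"uller,
On the optimal constants in Korn's and geometric rigidity estimates, in
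bounded and unbounded domains, under Neumann boundary conditions,
\emph{Indiana Univ. Math. J.} \textbf{65} (2016), 377--397.

\bibitem{Or}
D.~Ornstein,
A non-inequality for differential operators in the $L_1$ norm,
\emph{Arch. Rational Mech. Anal.} \textbf{11} (1962), 40--49.

\bibitem{Os}
A.~Os\c ekowski,
\emph{Sharp Martingale and Semimartingale Inequalities},
Birkh\"auser, Basel, 2012.

\bibitem{OSS}
Y.~Ouyang, D.~Spector, and C.~B.~Stockdale,
A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform
on $\R^n$, preprint, 2026, arXiv:2608.18068.

\bibitem{Su}
J.~Suh,
A sharp weak type $(p,p)$ inequality $(p>2)$ for martingale transforms
and other subordinate martingales,
\emph{Trans. Amer. Math. Soc.} \textbf{357} (2005), 1545--1564.

\end{thebibliography}
\end{document}
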